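# Constant-Time Solvability of Locally Checkable Labelings on Regular Trees is Undecidable

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that it is undecidable whether a locally checkable labeling problem on trees can be solved in a constant number of rounds in the LOCAL model. The result holds on $\Delta$-regular trees for every fixed $\Delta\ge3$. It holds for problems without inputs, given by a node constraint and an edge constraint, and under the promise that $O(\log^* n)$ rounds suffice. As a consequence, no computable function bounds the number of rounds needed by the problems that are solvable in constant time.

## 1 Introduction

A locally checkable labeling problem (LCL) asks for a labeling of a bounded-degree graph whose correctness can be verified in a ball of constant radius around each node. Colorings, maximal matchings and sinkless orientations are typical examples. An LCL is a finite object, so one may look for an algorithm that reads it and returns its distributed complexity. Naor and Stockmeyer [17], who introduced LCLs, proved that solvability in a constant number of rounds is undecidable on grids. On paths and cycles it is decidable, even with inputs [2].

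Trees lie between these two cases. One can decide whether an LCL on trees is solvable in $O(\log n)$ rounds, and compute its polynomial complexity when it is not [9, 11]. An LCL solvable deterministically in $o(\log n)$ rounds has complexity $O(1)$ or $\Theta(\log^* n)$ [10, 13]. Whether constant-time solvability is decidable has, to our knowledge, remained open [3, 13]. It is open even on regular trees without inputs, the usual setting of round elimination [7].

In this paper we answer the question negatively, in that restricted setting and for every degree $\Delta\ge3$. The obstacle is that a tree contains no grid on which a computation could be drawn and checked. A tree may be the *unfolding* of a grid, but that property is not locally checkable.

Our approach has a parallel in the work of Bozianu, Dima and Enea on the epistemic $\mu$-calculus [6]. They evaluate fixpoints on the unfolding of a finite system, in the presence of operators that compare different nodes of the unfolding. They refine the states until these operators commute with the unfolding map, and the fixpoints can then be computed in the finite system.

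We use a similar commutation to obtain a lower bound. A constant-time algorithm can be made to commute with unfolding. On the unfolding of a grid, it then gives the same label to any two nodes lying over the same grid point. On a tree that only resembles such an unfolding, the algorithm can refine its labels until two such nodes are told apart, and a fixed number of colors suffices for this. Two different colors thus certify that the tree is not the unfolding of a grid. The certificate can be forged in $O(\log^* n)$ rounds, but not in constant time. Our LCL asks for either such a certificate or a non-rejecting run of a counter machine.

A regular tree without inputs does not indicate the directions of a grid. We therefore ask the algorithm for an arbitrary orientation of the edges, and read the directions from it. A determinacy argument in the style of Marks [15] shows that, however the orientation is computed, some instance makes it describe a grid.

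Sections 2 and 3 give the definitions and discuss earlier results. Section 4 recalls the normal form of constant-time algorithms as a commutation property. Section 5 contains the reduction, and the last section comments on what remains open.

## 2 Preliminaries

A degree $\Delta\ge3$ is fixed throughout. Graphs are simple and connected, and all walks are non-backtracking. A *half-edge* is a node together with an edge incident to it. A finite tree is *regular* if all its nodes have degree $\Delta$ or $1$.

**PO graphs.** A *PO graph* is a $\Delta$-regular graph in which each node numbers its half-edges by the *ports* $1,\dots,\Delta$, and each edge carries an *arrow* pointing to one of its ends. A *PO tree* is a PO graph without cycles, so it is infinite. We reserve the word *orientation* for edge directions that are output by an algorithm.

**Unfoldings.** The *unfolding* $t_G$ of a PO graph $G$ is the tree of walks that start at some fixed node. The map $\pi:t_G\to G$ sends a walk to its last node, and we say that $y$ *lies over* $\pi(y)$. This map is a bijection between the neighbors of $y$ and those of $\pi(y)$. Copying ports and arrows along $\pi$ makes $t_G$ a PO tree. Nodes lying over the same node have isomorphic balls of every radius.

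**Counter machines.** A two-counter machine $M$ has a finite set of states $Q$, an initial state $q_0$, and two terminal states $\mathsf{acc}$ and $\mathsf{rej}$. Each non-terminal state has one instruction, of one of two forms:

- increment a counter and go to $q'$;
- if a counter is zero go to $q'$, otherwise decrement it and go to $q''$.

The machine starts with both counters at zero. It *accepts* if it reaches $\mathsf{acc}$ and *rejects* if it reaches $\mathsf{rej}$. Two-counter machines effectively simulate Turing machines [16], so the classical recursive inseparability theorem gives the following.

**Fact 1.** No algorithm answers "yes" on all accepting machines and "no" on all rejecting machines.

## 3 Locally Checkable Labelings on Trees

**Problems.** An LCL $\Pi$ consists of a finite alphabet, a radius $r$, and a finite list of allowed labeled balls of radius $r$ and maximum degree at most $\Delta$. A labeling assigns letters to nodes and half-edges. It is *correct at* $v$ if the labeled ball around $v$ is allowed, and *correct* if it is correct at every node. Our LCLs have no inputs.

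A *node-edge problem* is the special case in which only half-edges are labeled and there are two constraints. The multiset of labels at each node of degree $\Delta$ must belong to a given set $\mathcal V$. The pair of labels on each edge must belong to a given set $\mathcal E$.

**Algorithms.** In the deterministic LOCAL model [14], the nodes of an $n$-node tree have ports and distinct identifiers from $\{1,\dots,n^{c}\}$, for a constant $c\ge1$, and they know $n$. An algorithm with $T$ rounds computes the labels of a node and of its half-edges from the ball of radius $T$ around that node. The algorithm runs in *constant time* if $T$ does not depend on $n$.

We use two known results. The second only serves to sharpen the lower bound.

**Fact 2** ([14]). Fix $k$, and let $d$ be the number of nodes in a ball of radius $k$ of the infinite $\Delta$-regular tree. In $O(\log^* n)$ rounds, one can color any tree of maximum degree at most $\Delta$ with $d$ colors so that distinct nodes at distance at most $k$ have different colors.

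**Fact 3** ([13]). An LCL that can be solved in $o(\log^* n)$ rounds on trees of maximum degree at most $\Delta$ can be solved on them in constant time.

### 3.1 Comparison with other classification results

The undecidability proofs of [17] use graphs with many short cycles, on which neighboring cells of a computation can be compared directly. They do not apply to trees. The strongest lower bound we know for classifying LCLs on trees is Chang's EXPTIME-hardness result [9], which concerns the distinction between $O(1)$ and $\Theta(n)$ rounds.

On the positive side, constant-time solvability is decidable for input-free problems on *rooted* regular trees [4], and for edge-labeling problems with two labels on two-colored regular trees [5]. The classification of unrooted regular trees in [3] covers the complexities from $\Theta(\log n)$ upwards.

Several of our tools are borrowed. Arguments by covering maps go back to Angluin [1]. Theorem 1 below combines the Ramsey argument of [17] with the ordering of trees due to Göös, Hirvonen and Suomela [12]. Lemma 4 adapts the games of Marks [15], which were brought to the LOCAL model in [8].

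Modal unification also asks for a labeling defined by a rule of bounded depth. Wolter and Zakharyaschev [19] proved it undecidable in the presence of the universal modality. Their unifier locates the first place where a model departs from the run of a counter machine, and Proposition 2 follows the same plan. Pawlowski [18] has recently shown that unification is undecidable for the basic logic $\mathbf K$. We do not use these results. They concern formulas that look forward in arbitrary labeled models, whereas our algorithms see identifiers and run on a single unlabeled tree shape.

### 3.2 The classification problem

The problem studied here is to decide, given an LCL $\Pi$, whether $\Pi$ can be solved in constant time on regular trees. Our upper bounds will hold on all trees of maximum degree at most $\Delta$, and our lower bound already holds on regular trees. The result therefore applies to both classes, and a fortiori to LCLs with inputs.

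## 4 Revisiting Constant-Time Algorithms on Tree Unfoldings

A *rule of radius $T$* is a function $A$ that computes the labels of a node of a PO tree, and of its half-edges, from the ports and arrows in its ball of radius $T$. A rule sees no identifiers. It is *correct for $\Pi$* if it produces a correct labeling on every PO tree.

Nodes lying over the same node receive the same labels from $A$. Hence $A$ also defines a labeling $A(G)$ of every PO graph $G$, and the following diagram commutes, where $\pi^{-1}$ copies labels from $G$ to $t_G$:

$$
\begin{array}{ccc}
G & \longmapsto & A(G)\\
{\scriptstyle\text{unfold}}\downarrow\phantom{\scriptstyle\text{unfold}} & & \phantom{\scriptstyle\pi^{-1}}\downarrow{\scriptstyle\pi^{-1}}\\
t_G & \longmapsto & A(t_G)
\end{array}
\tag{1}
$$

Identifiers destroy this commutation, but in constant time they can be removed. We include a proof of this known fact in the form that we need.

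**Theorem 1** ([17, 12]). If $\Pi$ can be solved on regular trees in $T$ rounds for all $n$, then some rule of radius $T$ is correct for $\Pi$.

*Proof.* Let $r$ be the radius of $\Pi$. Let $B$ and $B'$ be the sizes of the balls of radius $T$ and $T+r+1$ in the infinite $\Delta$-regular tree. An *ordered ball* is such a ball of radius $T$, with ports and with a linear order on its nodes. There are finitely many up to isomorphism.

Consider the algorithm on $n$-node trees. Each $B$-element set $X\subseteq\{1,\dots,n\}$ defines a function $f_X$ on ordered balls: assign the identifiers of $X$ in increasing order, and return the output of the center. The number of possible functions does not depend on $n$. By Ramsey's theorem, for some large $n\equiv2\pmod{\Delta-1}$ there is a set $Y$ of $B'$ identifiers such that all $X\subseteq Y$ define the same function $f$.

We next order the nodes of any PO tree. For the path $x=x_0,\dots,x_k=y$ with $k\geq1$, put
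$$s(x,y)=\sum_{i=1}^{k}\varepsilon_i+\sum_{i=1}^{k-1}\tau_i .$$
Here $\varepsilon_i=1$ if the arrow between $x_{i-1}$ and $x_i$ points to $x_i$. Similarly, $\tau_i=1$ if the port of $x_i$ towards $x_{i-1}$ is smaller than its port towards $x_{i+1}$. All other terms are $-1$. The number $s(x,y)$ is odd, and $s(y,x)=-s(x,y)$.

For distinct $x,y,z$, all the terms of $s(x,y)+s(y,z)+s(z,x)$ cancel except the terms $\tau$ at the median of the three nodes. What remains is either one term, or three terms that do not all have the same sign. The sum is therefore $\pm1$, and its three summands cannot all be positive. So the relation $s(x,y)>0$ is a linear order. Its restriction to a ball depends only on the ports and arrows in that ball.

Let $A$ apply $f$ to the ball of radius $T$ ordered in this way. To see that $A$ is correct at a node $v$, take the ball of radius $T+r+1$ around $v$ and give it the identifiers of $Y$ in increasing order. Extend it to a regular tree with $n$ nodes by repeatedly attaching $\Delta-1$ new leaves to a leaf, using the remaining identifiers. On this tree the algorithm agrees with $A$ within distance $r$ of $v$, and the algorithm is correct at $v$. $\square$

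## 5 A Family of Labelings with an Undecidable Classification Problem

**Theorem 2.** For every $\Delta\ge3$, one can compute from a two-counter machine $M$ an LCL $\Pi_M$ without inputs such that:

1. $\Pi_M$ can be solved in $O(\log^* n)$ rounds on all trees of maximum degree at most $\Delta$;
2. if $M$ accepts, then $\Pi_M$ can be solved in constant time on these trees;
3. if $M$ rejects, then no rule is correct for $\Pi_M$, and $\Pi_M$ cannot be solved in constant time on regular trees.

Consequently, constant-time solvability of LCLs on regular trees is undecidable.

We view $M$ as a token that moves right, left, up and down, its counters being its distances to the left and bottom borders of a grid. The difficulty is that in a tree these distances may depend on the route taken.

**Example 1.** In the unfolding of a large square grid, going right and then up leads to one node, and going up and then right leads to another. Replace the branch that starts at the second node by a branch lying over a different grid point. If both points are far from the border, small balls look as they did before. Yet the two nodes may now have different distances to the left border, and a token that passes through the second one gets a wrong counter value.

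Our LCL lets the algorithm report such a defect by coloring the two nodes differently. We first explain how the four directions are read from an orientation.

Consider a tree of maximum degree at most $\Delta$ whose edges are oriented. For adjacent nodes $x,y$, let $b_m(x,y)$ be the number of walks of length $m$ that start with the step from $x$ to $y$ and whose last edge is oriented *against* the walk. For adjacent nodes $p,g$, put
$$\mathrm{val}(p,g)=\min\big(\{4\}\cup\{\,b_6(g,s)\mid s\ne p\text{ is a neighbor of }g\,\}\big).$$

**Definition 1.** Let $\ell\in\{1,2,3\}$. Two distinct nodes $x,x'$ are joined by an *$\ell$-link* if they have a common neighbor $p$ of degree $\Delta$ such that

- $\mathrm{val}(p,x)=\mathrm{val}(p,x')=4$, and
- $\mathrm{val}(p,g)=\ell$ for the other $\Delta-2$ neighbors $g$ of $p$.

We write $x\cdot\ell=x'$ if $x$ and $x'$ are joined by an $\ell$-link and neither has another $\ell$-link. The four *moves* are the partial functions
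$$yR=y\cdot1\cdot2,\qquad yL=y\cdot2\cdot1,\qquad yU=y\cdot1\cdot3,\qquad yD=y\cdot3\cdot1 .$$
Two moves are *perpendicular* if one is in $\{R,L\}$ and the other is in $\{U,D\}$. An *origin* is a node $y$ such that $yL$ and $yD$ are undefined, while $yRU$ and $yUR$ are defined.

**Lemma 1.** The move $L$ is the inverse of $R$, and $D$ is the inverse of $U$. A move is determined by the orientation within a constant radius, and displaces a node by at most $4$ edges. If $yRU$ and $yUR$ are both defined, they are distinct.

*Proof.* Each map $x\mapsto x\cdot\ell$ is a partial involution, which gives the first claim. The second is immediate. For the third, note that the middle node of a link determines its label, because $\Delta\ge3$. So the label sequences $1,2,1,3$ and $1,3,1,2$ describe non-backtracking walks from $y$, and these walks differ at their second link. In a tree they end at different nodes. $\square$

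The moves let $M$ run on the tree. We define the *successor* of a pair $(q,y)$, where $q$ is a state and $y$ is a node.

- If $q$ increments the first counter, the successor is $(q',yR)$. The pair is *blocked* if $yR$ is undefined.
- If $q$ tests the first counter, the successor is $(q',y)$ when $yL$ is undefined, and $(q'',yL)$ otherwise.
- The second counter is treated in the same way with $U$ and $D$.

Blocked pairs and pairs with a terminal state have no successor.

Let $d$ be the size of a ball of radius $16$ in the infinite $\Delta$-regular tree, and let $c$ color the nodes with $\{1,\dots,d\}$. A node $y$ is **flawed** if there are perpendicular moves $X,Y$ such that $yY$ is defined and neither of the following holds:

- **(a)** $yX$ and $yYX$ are both undefined;
- **(b)** $yXY$ and $yYX$ are both defined, and $c(yXY)=c(yYX)$.

The two nodes compared in (b) are at distance at most $16$.

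**Definition 2.** A solution of $\Pi_M$ consists of an orientation of the edges, a coloring $c$, and sets of nodes $Z_*$ and $Z_q$ for $q\in Q$. Call a pair $(q,y)$ *final* if $y\in Z_*$, or $q=\mathsf{acc}$, or $(q,y)$ is blocked. The constraints are:

- **(C1)** every origin is in $Z_{q_0}$;
- **(C2)** if $y\in Z_q$, then $(q,y)$ is final or has a successor $(q',y')$ with $y'\in Z_{q'}$;
- **(C3)** if $y\in Z_*$, then $y$ is flawed, or $yL\in Z_*$, or $yD\in Z_*$.

The orientation is encoded by labeling one half of each edge "head" and the other "tail". The color of a node and its membership in the sets form its label. By Lemma 1, all the constraints can be checked within a constant radius. So $\Pi_M$ is an LCL, and it is computable from $M$.

**Proposition 1.** $\Pi_M$ can be solved in $O(\log^* n)$ rounds.

*Proof.* Orient each edge towards the larger identifier, and take the coloring of Fact 2 with $k=16$. By Lemma 1, every origin is flawed, with $X=R$ and $Y=U$. Let $Z_*$ and $Z_{q_0}$ be the set of origins, and leave the other sets empty. $\square$

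Constant time does not allow us to separate all nearby nodes. It does allow us to separate those that differ in a quantity of bounded range, as the next lemma shows. This step plays the role of the refinement in [6]: after it, a comparison of colors accounts for a comparison that the verifier could not make itself. The number of colors does not depend on the range.

**Lemma 2.** Suppose that each node $z$ knows a value $\lambda(z)\in\{1,\dots,m\}$. In $O(m)$ rounds one can compute a coloring $c$ with $d$ colors such that, for all nodes $z,z'$ at distance at most $16$,
$$c(z)=c(z')\ \Longrightarrow\ \lambda(z)=\lambda(z').\tag{2}$$

*Proof.* In phase $i=1,\dots,m$, each node with $\lambda(z)=i$ collects the set of colors chosen in earlier phases within distance $16$. This set has fewer than $d$ elements, and the node takes the least color outside it. $\square$

Fix a number $N$. For $X\in\{L,D\}$, let $h_X(y)$ be the largest $i\le N+1$ such that $yX^i$ is defined. Put $\lambda=(h_L,h_D)$.

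**Lemma 3.** Suppose that $c$ satisfies (2) for this $\lambda$. Let $X\in\{L,D\}$, and let $Y$ be perpendicular to $X$. Suppose that $h_X(y)=a\le N$, that $yY$ is defined, and that none of the nodes $y,yX,\dots,yX^a$ is flawed. Then $h_X(yY)=a$.

*Proof.* Put $y_j=yX^j$. If $j<a$ and $y_jY$ is defined, then (a) fails at $y_j$, so (b) holds there. Thus $y_{j+1}Y$ and $y_jYX$ are defined, and by (2),
$$h_X(y_jYX)=h_X(y_{j+1}Y).\tag{3}$$
By induction, $y_jY$ is defined for all $j\le a$, and (3) holds for all $j<a$.

Since $a\le N$, the node $y_aX$ is undefined. So (b) fails at $y_a$ and (a) holds there, which gives $h_X(y_aY)=0$. A downward induction using (3) now gives $h_X(y_jY)=a-j$ for all $j\le a$. $\square$

**Proposition 2.** If $M$ accepts after $N$ steps, then $\Pi_M$ can be solved in $O((N+1)^2)$ rounds.

*Proof.* Orient each edge towards the larger identifier. Compute $\lambda$, which has at most $(N+2)^2$ values, and the coloring of Lemma 2. Then define the sets as follows.

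- $Z_*$ contains the nodes from which a flawed node can be reached by at most $N$ moves from $\{L,D\}$.
- $Z_q$ contains the nodes $y$ such that a final pair is reached from $(q,y)$ in at most $N$ successor steps.

These sets take $O(N+1)$ further rounds to compute, and they satisfy (C2) and (C3) by construction.

Suppose that (C1) fails at an origin $y_0$, and let $(q_t,a_t,b_t)_{t\le N}$ be the computation of $M$. No pair reached from $(q_0,y_0)$ within $N$ steps is final. We show by induction on $t\le N$ that the pair reached after $t$ steps exists and has the form $(q_t,y_t)$ with $\lambda(y_t)=(a_t,b_t)$.

This holds for $t=0$. Assume it for some $t<N$, and note that $a_t,b_t<N$. The pair $(q_t,y_t)$ is not final, so it is not blocked and $y_t\notin Z_*$. Suppose that $q_t$ acts on the first counter; the other case is symmetric.

The node $y_tL$ is undefined exactly when $a_t=0$, so a zero test has the same outcome as in $M$. A move $L$ decreases $h_L$ by one. A move $R$ increases $h_L$ by one, because $y_tRL=y_t$. Since $y_t\notin Z_*$, Lemma 3 applies with $X=D$, and neither move changes $h_D$. This completes the induction.

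The pair reached after $N$ steps has state $\mathsf{acc}$ and is therefore final, a contradiction. $\square$

We turn to the lower bound. The orientation is chosen by the algorithm, which could try to avoid ever describing a grid. The next lemma shows that the instance can dictate the orientation of many edges at once.

**Definition 3.** A *scaffold* is a finite graph $H$ of maximum degree at most $\Delta$, in which each node of degree $k$ is given $\Delta-k$ dangling edges, called *stubs*. Each stub is marked *in* (towards $H$) or *out*. A *completion* of $H$ is a PO graph obtained by attaching a separate infinite tree to each stub.

**Lemma 4.** Let $A$ be a rule that outputs an orientation on every PO tree. Every scaffold has a completion $G$ such that $A(G)$ orients each stub according to its mark.

*Proof.* Let $T$ be the radius of $A$. For an edge $\{u,v\}$ of a PO graph, the *side of $u$* is the tree of walks from $u$ that do not begin with this edge. Such a walk is named by the sequence of ports through which it leaves its nodes. The *$k$-th layer* of the side records, for each of its walks of length $k$, the arrow on the last edge and the port through which the last node is entered.

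Once the port of the edge at $u$ and the earlier layers are fixed, there is a finite nonempty set of possible $k$-th layers. Any two sides can be joined into a PO tree. The orientation that $A$ gives to the edge is determined by its ports, its arrow, and the first $T$ layers of both sides.

For each port $i$ and each mark, consider the following game between two players, $u$ and $v$. The edge $\{u,v\}$ has port $i$ at both ends, and its arrow points to $v$. For $k=1,\dots,T$, player $u$ chooses the $k$-th layer of its side, and then player $v$ chooses the $k$-th layer of its side.

- For the mark *in*, a player wins if $A$ orients the edge away from that player's end.
- For the mark *out*, a player wins if $A$ orients the edge towards that player's end.

The game is finite, and each play has exactly one winner. Hence one of the players has a winning strategy. Whichever player it is, the strategy gives that player's $k$-th layer as a function of the opponent's first $k$ layers.

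Choose arbitrary ports for the half-edges and stubs of $H$, and arbitrary arrows for its edges. To a stub at a node $x$ with port $i$, attach a new node $x^*$ through its own port $i$. Choose the arrow so that $x^*$ is the end of the winning player in the game for $i$ and the mark of the stub.

We build the trees rooted at all the nodes $x^*$ simultaneously. At stage $k\le T$, the $k$-th layer of the side of $x^*$ is the answer of the winning strategy to the first $k$ layers of the side of $x$. This is well defined. A walk from $x$ must cross a stub before it enters an attached tree, so a walk of length at most $k$ meets only the first $k-1$ layers of such a tree. These have already been built. After stage $T$, extend the trees arbitrarily.

In the resulting graph $G$, the two sides of each stub form a play won by $x^*$. So the stub is oriented as marked. $\square$

We now build a scaffold that describes the grid $\{0,\dots,K\}^2$, for $K\ge1$, using only the orientation of its stubs. It is made of three kinds of pieces.

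**Blocks.** Let $m\ge3$ and $w\le4$. A *block of height $m$ and weight $w$* at a node $x$ is an edge $\{x,y\}$ followed by a complete $(\Delta-1)$-ary tree of depth $m-2$ rooted at $y$. Each leaf of this tree carries $\Delta-1$ stubs. There are $(\Delta-1)^{m-1}\ge4$ stubs in all, and exactly $w$ of them are marked *in*. When the marks are respected, $b_m(x,y)=w$.

**Tags.** Let $\ell\in\{0,1,2,3\}$. A *tag of value $\ell$* at a node $p$ is a new neighbor $g$ of $p$, which carries one block of height $6$ and weight $\ell$. The node $g$ has $\Delta-2$ further neighbors, called *spoilers*. Each spoiler carries one block of height $5$ and $\Delta-2$ blocks of height $3$, all of weight $4$. When the marks are respected, every spoiler $s$ of $g$ satisfies
$$b_6(g,s)\ge4\qquad\text{and}\qquad b_4(g,s)\ge4.\tag{4}$$

**The honeycomb.** For $0\le i,j\le K$, take two *junctions* $(i,j)$ and $(i,j)'$. Join $(i,j)'$

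- to $(i,j)$ by an edge labeled $1$;
- to $(i+1,j)$ by an edge labeled $2$, if $i<K$;
- to $(i,j+1)$ by an edge labeled $3$, if $j<K$.

Subdivide each edge labeled $\ell$ by a *connector* that carries $\Delta-2$ tags of value $\ell$. Bring each junction to degree $\Delta$ by attaching further connectors, each carrying $\Delta-1$ tags of value $0$. Call the resulting scaffold $H_K$. Its stubs are exactly those of its blocks.

**Lemma 5.** Let $G$ be a completion of $H_K$ with an orientation that respects the marks, and copy this orientation to $t_G$. Let $y$ lie over $(i,j)$. Then $yR$, $yL$, $yU$ and $yD$ lie over $(i+1,j)$, $(i-1,j)$, $(i,j+1)$ and $(i,j-1)$ respectively. Each is defined exactly when the corresponding point is in $\{0,\dots,K\}^2$.

*Proof.* Walks in $t_G$ correspond to walks in $G$, so we may compute $\mathrm{val}$ in $G$. Let $p$ be a connector.

If $g$ is a tag of value $\ell$ at $p$, then the block of $g$ contributes $\ell$ to the minimum that defines $\mathrm{val}(p,g)$. By (4), each spoiler contributes at least $4$. Hence $\mathrm{val}(p,g)=\ell$.

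Now let $x$ be a junction adjacent to $p$. Every other neighbor $p'$ of $x$ is a connector, so it has a tag $g'$ with a spoiler $s'$. Considering the walks that begin with $x,p',g',s'$, we get $b_6(x,p')\ge b_4(g',s')\ge4$. Hence $\mathrm{val}(p,x)=4$.

All neighbors of a junction are connectors, and a connector with tags of value $0$ gives no link. So the $\ell$-links at a node lying over a junction are exactly the copies of the honeycomb edges labeled $\ell$ at that junction. There is at most one for each $\ell$. The claim now follows from Definition 1. $\square$

**Proposition 3.** If $M$ rejects, then no rule is correct for $\Pi_M$.

*Proof.* Suppose that $A$ is correct for $\Pi_M$. Let $K\ge1$ bound the counters in the rejecting computation. Let $G$ be the completion of $H_K$ given by Lemma 4, and consider the correct labeling $A(t_G)$. By diagram (1), its orientation is copied from $A(G)$, so Lemma 5 applies. Call a node of $t_G$ a *grid node* if it lies over some $(i,j)$.

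No grid node $y$ is flawed. Indeed, let $X,Y$ be perpendicular, with $yY$ defined. If $yX$ is undefined, then $\pi(y)$ and $\pi(yY)$ are both on the border in direction $X$, and (a) holds. Otherwise $yXY$ and $yYX$ are both defined and lie over the same point. They have the same color by diagram (1), and (b) holds.

By (C3) and induction on $i+j$, no node lying over $(i,j)$ is in $Z_*$.

A node $y_0$ lying over $(0,0)$ is an origin, so $y_0\in Z_{q_0}$ by (C1). By Lemma 5 and the choice of $K$, the sequence of successors of $(q_0,y_0)$ stays in the grid nodes, is never blocked, and projects onto the computation of $M$. None of its pairs is final. By (C2), every pair $(q,y)$ of this sequence satisfies $y\in Z_q$. Its last pair has state $\mathsf{rej}$, is not final, and has no successor. This violates (C2). $\square$

*Proof of Theorem 2.* Items 1 and 2 are Propositions 1 and 2. Item 3 follows from Proposition 3 and Theorem 1. An algorithm for constant-time solvability, applied to $\Pi_M$, would contradict Fact 1. $\square$

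By Fact 3, when $M$ rejects, the complexity of $\Pi_M$ on trees of maximum degree at most $\Delta$ is $\Theta(\log^* n)$. The theorem transfers to node-edge problems by the usual device of writing neighborhoods into the labels.

**Theorem 3.** Theorem 2 also holds with a node-edge problem $\Pi'_M$ in place of $\Pi_M$.

*Proof.* Let $r$ be the radius of $\Pi_M$. In a labeled infinite $\Delta$-regular tree, let $\sigma(u,v)$ be the isomorphism type of the side of $u$ cut at depth $r$. This type records the labels of its nodes and of all their half-edges, with the half-edge from $u$ to $v$ singled out. The intended new label of that half-edge is $(\sigma(u,v),\sigma(v,u))$.

Let $\mathcal E$ consist of the pairs $\{(\alpha,\beta),(\beta,\alpha)\}$. Let $\mathcal V$ consist of the multisets of intended labels at the center of a labeled $\Delta$-regular ball of radius $r+1$, where the labeling is correct at the center.

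For the upper bounds, each node of degree less than $\Delta$ simulates attached trees of constant depth, so that all nodes within distance $r+1$ of a real node have degree $\Delta$. We solve $\Pi_M$ on this tree, which has $O(n)$ nodes, and output the intended labels.

For the lower bound, take a solution of $\Pi'_M$ on a PO tree. Each node reads its old labels from the first components of its new labels, and these readings agree by the node constraint. By induction on $j\le r$, every first component is truthful down to depth $j$. Indeed, by the node constraint, a first component cut at depth $j+1$ is assembled from the labels of the node and the second components on its other half-edges, cut at depth $j$. By the edge constraint, these are first components at the neighbors.

The ball of radius $r$ around each node is therefore the one that witnesses its node constraint, and it is allowed. So a rule that is correct for $\Pi'_M$ gives a rule that is correct for $\Pi_M$. Proposition 3 and Theorem 1 give item 3. $\square$

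**Corollary 1.** There is no computable function $\beta$ such that every node-edge problem $\Pi$ that is solvable in constant time on regular trees is solvable on them in $\beta(\Pi)$ rounds.

*Proof.* There are finitely many rules of a given radius, and the correctness of each can be tested on finitely many balls. So we could decide whether some rule of radius $\beta(\Pi'_M)$ is correct for $\Pi'_M$. By Theorems 1 and 3, the answer is yes when $M$ accepts and no when $M$ rejects. This contradicts Fact 1. $\square$

## 6 Conclusions and comments

We have shown that the complexities $O(1)$ and $\Theta(\log^* n)$ cannot be separated algorithmically for LCLs on trees, even on $3$-regular trees without inputs. In particular, no algorithm computes the asymptotic complexity of every LCL on trees. The degree cannot be lowered, since the problem is decidable on paths [2].

Our reduction does not settle whether $O(\log^* n)$ can be separated from $\Omega(\log n)$ on trees. Every $\Pi_M$ is solvable in $O(\log^* n)$ rounds, because an algorithm that can break symmetry need not commute with unfolding. A reduction for that boundary would need a certificate that remains sound in the presence of a distance coloring.

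The proof also depends on the trees being unrooted. In a rooted unfolding, two nodes over the same grid point may have different paths to the root, and a constant-time algorithm can see the difference. We do not know whether constant-time solvability is decidable on rooted trees with inputs.
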